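# Fluctuations of the optimal matching displacement in all dimensions $d\ge3$, with the optimal linearization exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldman and Huesmann proved that the rescaled displacement of the optimal matching converges to a curl-free Gaussian free field in dimensions two and three, and conjectured the same in higher dimensions. We prove this conjecture. We also determine the exponent of the linearization error: at $R$ times the interparticle distance, the relative error is $R^{-3/2}$ for $d=3$ and $R^{-2+o(1)}$ for $d\ge4$. For $d=3$ the rescaled error has an explicit non-Gaussian limit.

## 1. Introduction

Let $d\ge3$, $R,L\ge1$ and $n=(RL)^d\in\mathbb N$. Let $X_1,\dots,X_n$ be independent and uniform on $\mathbb T_L=\mathbb R^d/L\mathbb Z^d$, and put $\mu^{R,L}=R^{-d}\sum_i\delta_{X_i}$. We identify objects on the torus with periodic objects on $\mathbb R^d$.

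Let $T$ be the quadratic optimal map from Lebesgue measure to $\mu^{R,L}$. For $f\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ and $\theta\in\{0,1\}$ set
$$Z_\theta(f)=R^{d/2}\int_{\mathbb R^d} f\big((1-\theta)y+\theta T(y)\big)\cdot(y-T(y))\,dy .$$
Thus $Z_1$ is the field $Z^{R,L}$ of [GH], and $Z_0=R^{d/2}(\mathrm{id}-T)$.

The ansatz of [CLPS] predicts $Z_\theta\approx\nabla u$, where $\Delta u=R^{d/2}(\mu^{R,L}-1)$. Let $f^L$ be the periodization of $f$, and let $\phi^L$ be the mean-zero solution of $-\Delta\phi^L=\operatorname{div}f^L$. Then
$$\nabla u(f)=R^{-d/2}\sum_i\phi^L(X_i).\tag{1}$$
For $L=\infty$ we take $f^\infty=f$ and the decaying solution $\phi^\infty$. The curl-free Gaussian free field is $\nabla\Psi(f)=\mathcal W(\phi^\infty)$, where $\mathcal W$ is white noise.

Fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\geq 0$ and $\int\eta=1$, and put $\eta_s=s^{-d}\eta(\cdot/s)$. We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$.

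### Previous results

Building on [GHO], Goldman and Huesmann [GH] bound $Z_1-\nabla u$ by $CR^{(d-4)/2}$ in negative Sobolev norms. This gives $Z_1\to\nabla\Psi$ for $d=3$, with linearization error $R^{-1/2}$. They also prove a renormalized version for $d=2$, and leave $d\ge4$ open.

Later central limit theorems for empirical potentials [EP] and for functionals of the empirical map [K] allow general densities, but also require $d\le3$. Fluctuations of the total *cost* were determined by Feng and Mordant [FM] for $2\le d\le4$ and by Feng [F] for $d\ge5$. To my knowledge, [GH] remains the best result for the displacement field in $d\geq3$.

### New results

**Theorem A.** Let $d\ge3$ and $2\le p<\infty$, and let $R,L\to\infty$ in an arbitrary way.

1. If $\gamma>d(1-1/p)$, then $Z_1\to\nabla\Psi$ in law in $W^{-\gamma,p}_{\rm loc}$.
2. If $\gamma>d/2-1$, the same holds for $Z_0$ and for $\eta_{1/R}*Z_1$.

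In each case, all moments of the $W^{-\gamma,p}(B_\ell)$ norm stay bounded, for every $\ell$. The same statements hold for fixed $L$ and $R\to\infty$, the limit being the centered Gaussian field with variance $\int_{\mathbb T_L}(\phi^L)^2$.

For $L=1$, part 2 is a central limit theorem for the unsmoothed empirical Brenier map on the torus, since $Z_0=\sqrt n\,(\mathrm{id}-T)$.

To describe the next order, define
$$F^L=\tfrac\theta2\big(Df^L+(Df^L)^T\big)+\tfrac12\nabla^2\phi^L,\qquad Q(f)=\int_{\mathbb T_L}F^L\,(\eta_{1/R}*\nabla u)\cdot(\eta_{1/R}*\nabla u).$$

**Theorem B.** Let $d\ge3$, $q<\infty$ and $\varepsilon>0$. There is $C=C(d,q,\varepsilon,f,\eta)$ such that, for all $R,L\ge1$,
$$\big\|Z_\theta(f)-\nabla u(f)+R^{-d/2}Q(f)\big\|_q\le CR^{-2+\varepsilon}$$
and
$$\|Z_\theta(f)-\nabla u(f)\|_q\le C\begin{cases}R^{-3/2},&d=3,\\ R^{-2+\varepsilon},&d\ge4.\end{cases}$$

Both exponents are optimal.

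**Theorem C.**

1. Let $d=3$ and $R,L\to\infty$. Then $R^{3/2}(Z_\theta(f)-\nabla u(f))\to-I_2(\mathsf b^\infty)$ in law. Here $I_2$ is the double Wiener–Itô integral and, with $\Gamma^\infty=1/(4\pi|\cdot|)$,
$$\mathsf b^\infty(a,a')=\int_{\mathbb R^3}F^\infty(y)\,\nabla\Gamma^\infty(y-a)\cdot\nabla\Gamma^\infty(y-a')\,dy.$$
If $\theta=1$ and $f\ne0$, the limit is nonzero and not Gaussian.
2. Let $d\ge3$, and let $f\neq0$ be the gradient of a function in $C_c^\infty(\mathbb R^d)$. There is $c>0$ such that $\|Z_1(f)-\nabla u(f)\|_2\ge cR^{-2}$ for all large $R$ and $L$.

We do not remove the $\varepsilon$ for $d\ge4$, and we do not treat $d=2$.

### Method

The error $Z_\theta(f)-\nabla u(f)$ is the integral of an essentially quadratic function of the displacement. Bounding the integrand in absolute value gives $R^{(d-4)/2}$. We capture the cancellations by estimating the effect of resampling one point.

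This effect is governed by the operator $-\operatorname{div}((DT)^{-1}\nabla\,\cdot\,)$. It has no uniform ellipticity, but the components of $T$ are exact solutions, so the displacement is its corrector. We show that a growth bound on the displacement alone gives an almost sharp expansion of its Green function (Proposition 3).

Controlling Green functions through correctors is an idea from uniformly elliptic homogenization [AL, BGO], as is combining them with a variance inequality [GO]. Resampling a point by gradually transferring its mass is used in [F] for the cost. The integration by parts in Section 8 is related to one in [FM].

## 2. Notation and inputs

In Sections 2–5 and 8 we dilate space by $R$, keeping the names $X_i$ and $T$. So $N=RL$, the torus $\mathbb T=\mathbb T_N$ has volume $n$, and $\mu=\sum_i\delta_{X_i}$. Theorem B is trivial for bounded $N$, so we assume $N\ge10$.

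For a point of a torus, $|y|$ is its distance to $0$. For a vector it is the Euclidean norm. We put $\langle y\rangle=1+|y|$. Constants never depend on $R$ or $L$.

Let $\Gamma$ be the mean-zero solution of $-\Delta\Gamma=\delta_0-1/n$. Put $\tilde\Gamma=\eta*\Gamma$ and $\tilde\Gamma_a=\tilde\Gamma(\cdot-a)$. We use the standard bounds
$$|\nabla^j\Gamma(y)|\le C|y|^{2-d-j},\qquad|\nabla^j(\eta_s*\Gamma)(y)|\le C(s+|y|)^{2-d-j}\quad(0<s\le N).\tag{2}$$
We also use Rosenthal's inequality in the form
$$\Big\|\int h\,d(\mu-1)\Big\|_q\le C_q\big(\|h\|_{L^2}+\|h\|_{L^\infty}\big).\tag{3}$$

Let $\nu\ge0$ be a measure of mass $n$ on $\mathbb T$. By [C], the optimal map from Lebesgue measure to $\nu$ is unique and equals $\mathrm{id}+v_\nu$. Here $v_\nu=\nabla\varphi_\nu$, the function $\varphi_\nu$ is periodic, $y\mapsto\frac12y\cdot y+\varphi_\nu(y)$ is convex, and $|v_\nu|\le\sqrt dN$. If $\nu$ has a smooth positive density, the map is a smooth diffeomorphism.

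Let $\square_r=[-r/2,r/2)^d$ and
$$\Theta_r(\nu)=r^{-d}\,W_2^2\big(\nu|_{\square_r},\,r^{-d}\nu(\square_r)\,\mathrm{Leb}|_{\square_r}\big),\qquad h_r(\nu)=-(\eta_r*\nabla\Gamma*\nu)(0).$$
Let $\mathcal R$ consist of $N$ and the dyadic numbers in $[1,N]$. We quote two results, valid for all $d\ge3$.

**(I1)** [GH, Theorem 4.1]. Suppose $C\le r_*\le N/C$ and $\Theta_r(\nu)\le r_*^2$ for all $r\in\mathcal R$. Then, for $r\ge Cr_*$, every pair $(x,y)$ in the support of the optimal plan from $\nu$ to Lebesgue measure with $x\in B_r$ satisfies $|y-x-h_r(\nu)|\le Cr(r_*/r)^{2/(d+2)}$.

**(I2)** [GH, Lemma 4.4]. For $1\le r\le N$ and $\lambda\ge C$, we have $\mathbb P(\Theta_r(\mu)\ge\lambda)\le\exp(-c\lambda r^{d-2})$.

Let $X_1'$ be an independent uniform point. Put $\mu'=\mu-\delta_{X_1}+\delta_{X_1'}$ and $\mu_t=(1-t)\mu+t\mu'$. For fixed $\delta\in(0,1/4)$ and $a\in\mathbb T$, define
$$K_a=1+\sup_{t\in[0,1]}\operatorname*{ess\,sup}_y\ \langle y-a\rangle^{-\delta}|v_{\mu_t}(y)|.$$

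**Lemma 1.** For every $q<\infty$, the quantities $\mathbb EK_0^q$, $\mathbb E[K_{X_1}^q\mid X_1]$ and $\mathbb E[K_{X_1'}^q\mid X_1']$ are at most $C(d,\delta,q,\eta)$.

*Proof.* Put $M(\nu)=1+\max_{r\in\mathcal R}(\Theta_r(\nu)+|h_r(\nu)|)$. Apply (I1) with $r_*$ and $r$ comparable to $M(\nu)^{1/2}$ and $r$ dyadic. If $r_*$ is too large for this, use $|v_\nu|\le\sqrt dN$. In both cases $|v_\nu(y)|\le CM(\nu)$ for almost every $y$ with $|y+v_\nu(y)|\le\sqrt d$.

Set $\bar M(\nu)=\sup_{z\in\mathbb Z^d}(1+|z|)^{-\delta}M(\nu(\cdot+z))$, where $|z|$ is the Euclidean norm. Then $|v_\nu(y)|\le C\bar M(\nu)(\langle y\rangle+|v_\nu(y)|)^\delta$, and therefore
$$|v_\nu(y)|\le C\bar M(\nu)^2\langle y\rangle^\delta.$$
Since $W_2^2$ is jointly convex and $h_r$ is linear, $\bar M$ is convex. Hence $K_0\le C(\bar M(\mu)+\bar M(\mu'))^2$.

By (2) and (3), $\|h_r(\mu)\|_q\le Cr^{1-d/2}$. Summing this bound and (I2) over $\mathcal R$ shows that $M(\mu)$ has bounded moments. So does $\bar M(\mu)$, by stationarity and summation over $z$ for $q>d/\delta$. This proves the first bound.

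Let $a=X_1+\xi$, with $\xi$ independent and uniform in $\square_1$. Then
$$K_{X_1}\le CK_a\le C\big(\bar M(\mu(\cdot+a))+\bar M(\mu'(\cdot+a))\big)^2.$$
The second term in the bracket has the law of $\bar M(\mu)$, because $a$ is independent of $\mu'$. By exchangeability and stationarity, the $q$-th moment of the first is $\mathbb E[\bar M(\mu)^q\mu(\square_1)]\le C$. Finally, $K_{X_1}$ is independent of $X_1$ by translation invariance. The case of $X_1'$ is symmetric. ∎

## 3. The Green function of the linearized Monge–Ampère operator

This section is deterministic. Let $\varphi\in C^\infty(\mathbb T)$ be such that $A=I+\nabla^2\varphi$ is positive definite. Put
$$v=\nabla\varphi,\qquad T=\mathrm{id}+v,\qquad dm=(1+\operatorname{tr}A)\,dy.$$
For a smooth function $w$, write $e=\nabla w\cdot A^{-1}\nabla w$. We will repeatedly use
$$|\nabla w|^2\le e\operatorname{tr}A,\qquad\nabla(\zeta\circ T)=A\,\nabla\zeta(T).\tag{4}$$

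**Lemma 2.** Let $B\subset\mathbb R^d$ be a ball of radius $r\ge\sup_B|v|$, and let $\bar w$ be a Lebesgue median of $w$ on $B$. Then
$$m(B)\le C_dr^d,\qquad\int_B|w-\bar w|^2dm\le C_dr^2\int_Be.$$

*Proof.* We have $\operatorname{tr}A=d+\operatorname{div}v$. For $h\ge0$, integration by parts and the $L^1$ trace inequality give
$$\int_Bh\,dm\le(d+1)\int_Bh+r\int_{\partial B}h+r\int_B|\nabla h|\le C\int_B(h+r|\nabla h|).$$
Taking $h=1$ gives the first claim.

Now take $h=(w-\bar w)^2$. Each of the functions $(w-\bar w)_\pm^2$ vanishes on half of $B$, so the $L^1$ Poincaré inequality gives $\int_Bh\le Cr\int_B|\nabla h|$. By (4), $\int_B|\nabla h|\le2(\int_Bh\,dm)^{1/2}(\int_Be)^{1/2}$. The second claim follows. ∎

**Proposition 3.** Let $\delta\in(0,1/4)$ and $K\ge1$, and assume $|v(y)|\le K\langle y\rangle^\delta$ on $\mathbb T$. Let $k\ge0$ be smooth and supported in $\{|y|\le K\}$, with $\int k=1$. If
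$$-\operatorname{div}(A^{-1}\nabla\psi)=k-1/n,$$
then, with $C=C(d,\delta,\eta)$ and for every $y\in\mathbb T$,
$$\int_{B_1(y)}|\nabla\psi-A\nabla\tilde\Gamma|\le CK^C(1+\|k\|_{L^2})\,\langle y\rangle^{-d+(d+3)\delta}.$$

No bound on $A$ or $A^{-1}$ enters this estimate.

*Proof.* We use two parameters $\lambda\in(0,1/4)$ and $\Lambda\ge2/\lambda$, to be fixed in terms of $d,\delta,\eta$. Constants $C$ depend on neither, and $C_\lambda$ does not depend on $\Lambda$. The letter $S$ denotes any quantity $C'K^{C'}(1+\|k\|_{L^2})$, where $C'$ may depend on both.

**Step 1: the energy estimate.** Put
$$w=\psi-\tilde\Gamma\circ T,\qquad\xi=\nabla\tilde\Gamma(T)-\nabla\tilde\Gamma,\qquad\kappa=k-\eta.$$
Then $\nabla\psi-A\nabla\tilde\Gamma=\nabla w+A\xi$, and
$$-\operatorname{div}(A^{-1}\nabla w+\xi)=\kappa.\tag{5}$$
For $\tau\in[0,1]$ we have $\langle y+\tau v(y)\rangle\ge\langle y\rangle/(4K^2)$. By (2) and the divergence theorem,
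$$|\xi(y)|\le CK^C\langle y\rangle^{\delta-d},\qquad m(B_1(y))\le CK\langle y\rangle^\delta.\tag{6}$$
In particular $\int|\xi|^2dm\le S^2$.

Since $\int\kappa=0$, Lemma 2 on the Euclidean ball $B_{4K^2}$ gives $|\int\kappa w|\le S(\int_{\mathbb T}e)^{1/2}$. Here we used that this ball covers $\mathbb T$ at most $CK^{2d}$ times. Testing (5) with $w$ and using (4) now yields
$$\int_{\mathbb T}e\le S^2.\tag{7}$$

**Step 2: a weighted supremum.** Put
$$r_0=(100d\Lambda K)^2,\qquad\omega(y)=r_0+|y|,\qquad\rho(y)=\Lambda K\omega(y)^\delta,\qquad\beta=d-3\delta.$$
Then $|v|\le\rho/\Lambda$ and $1\le\rho\le\omega/(100d)$, and $\rho$ is $\frac1{100}$-Lipschitz.

If $N\le r_0$, the proposition follows from (4), (6) and (7). So assume $N>r_0$. Then $\rho\le N/100$, and the balls used below embed in $\mathbb T$. Define
$$\mathcal E(y)=\Big(\rho(y)^{-d}\int_{B_{\rho(y)}(y)}e\Big)^{1/2},\qquad\mathcal M=\sup_{\mathbb T}\omega^\beta\mathcal E<\infty.$$
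By (4) and Lemma 2,
$$\int_{B_{\rho(y)}(y)}|\nabla w|\le C\mathcal M\rho(y)^d\omega(y)^{-\beta}.\tag{8}$$
In view of (6) and (8), it suffices to prove $\mathcal M\le S$.

For $|y|\le r_0$, (7) gives $\omega(y)^\beta\mathcal E(y)\le S$. From now on fix $y$ with $|y|>r_0$, and write
$$r=\rho(y),\qquad s=\lambda r,\qquad D(z)=r+|z-y|.$$
Note that $\rho\le D$, so $|v|\le D/8$ on $\mathbb T$. On $B_{4r}(y)$, the functions $\rho$ and $\omega$ are within a factor $2$ of their values at $y$. Also $|v|\le s$ and $\kappa=0$ there. Covering this ball by boundedly many balls $B_{\rho(z)}(z)$ gives
$$\int_{B_{4r}(y)}e\le Cr^d\mathcal M^2\omega(y)^{-2\beta}.\tag{9}$$

**Step 3: reduction to an averaged gradient.** Take a cutoff $\chi$ equal to $1$ on $B_{3r/2}(y)$ and supported in $B_{2r}(y)$, with $|\nabla\chi|\le C/r$. Since $|v|\le D/8$, the function $\chi\circ T$ equals $1$ on $B_r(y)$ and vanishes outside $B_{3r}(y)$.

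For a constant $\bar w$, test (5) with $\chi(T)^2(w-\bar w)$. This gives
$$\int\chi(T)^2e=-\int\chi(T)^2\xi\cdot\nabla w-2\int\chi(T)(w-\bar w)\nabla\chi(T)\cdot(\nabla w+A\xi).$$
By (4) and Young's inequality,
$$\int_{B_r(y)}e\le Cr^{-2}\int_{B_{3r}(y)}|w-\bar w|^2dm+C\int_{B_{3r}(y)}|\xi|^2dm.\tag{10}$$

Let $w_s=\eta_s*w$. Cover $B_{3r}(y)$ by balls $B_s(z_i)$ whose doubles lie in $B_{4r}(y)$ and have bounded overlap. If $\bar w_i$ is a median of $w$ on $B_{2s}(z_i)$, then
$$|w_s-\bar w_i|^2\le Cs^{-d}\int_{B_{2s}(z_i)}|w-\bar w_i|^2\quad\text{on }B_s(z_i).$$
Applying Lemma 2 on each doubled ball and summing gives
$$\int_{B_{3r}(y)}|w-w_s|^2dm\le Cs^2\int_{B_{4r}(y)}e.$$
Take $\bar w=w_s(y)$ in (10), and use (6), (9) and $m(B_{3r}(y))\le Cr^d$. We obtain
$$\mathcal E(y)\le(C\lambda\mathcal M+S)\,\omega(y)^{-\beta}+C\sup_{B_{3r}(y)}|\nabla w_s|.\tag{11}$$

**Step 4: the averaged gradient.** Fix $y'\in B_{3r}(y)$ and an index $i$. Put $\zeta=(\eta_s*\partial_i\Gamma)(y'-\cdot)$, so that $\partial_iw_s(y')=\int\nabla\zeta\cdot\nabla w$. Testing (5) with $\zeta\circ T$ gives
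$$\partial_iw_s(y')=\int(\nabla\zeta-\nabla\zeta(T))\cdot\nabla w+\int\zeta(T)\kappa-\int\nabla\zeta(T)\cdot A\xi=:J_1+J_2+J_3.$$
By (2) and $|v|\le D/8$,
$$|\nabla^j\zeta(z+\tau v(z))|\le C_\lambda D(z)^{1-d-j}\qquad(j=1,2,\ \ 0\le\tau\le1).$$

Hence $|J_1|\le C_\lambda\Lambda^{-1}\int D^{-d-1}\rho\,|\nabla w|$. Both $D$ and $\rho$ vary by a bounded factor on every ball $B_{\rho(z)/2}(z)$. So Fubini's theorem and (8) give
$$|J_1|\le\frac{C_\lambda}\Lambda\mathcal M\int D^{-d-1}\rho\,\omega^{-\beta}.$$
We split this integral, recalling that $\rho\,\omega^{-\beta}=\Lambda K\omega^{4\delta-d}$.

- The region $\omega\ge\omega(y)/2$ contributes at most $Cr\omega(y)^{-\beta}\int D^{-d-1}\le C\omega(y)^{-\beta}$.
- On its complement $D\ge\omega(y)/2$. The contribution is at most $C\omega(y)^{-d-1}\Lambda K\omega(y)^{4\delta}=Cr\omega(y)^{-1-\beta}\le C\omega(y)^{-\beta}$.

Thus $|J_1|\le C_\lambda\Lambda^{-1}\mathcal M\omega(y)^{-\beta}$.

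Next, $T$ maps the support of $\kappa$ into $\{|x|\le r_0/2\}$, where $|\nabla\zeta|\le C_\lambda\omega(y)^{-d}$. Since $\int\kappa=0$ and $\int|\kappa|\le2$, we get $|J_2|\le S\omega(y)^{-d}$.

Finally, by (6),
$$|J_3|\le S\int\langle z-y\rangle^{-d}\langle z\rangle^{2\delta-d}dz\le S\langle y\rangle^{2\delta-d}\log\langle y\rangle\le S\omega(y)^{-\beta}.$$

Insert these three bounds into (11) and take the supremum over $y$:
$$\mathcal M\le(C\lambda+C_\lambda/\Lambda)\mathcal M+S.$$
Choose $\lambda$ small and then $\Lambda$ large. This gives $\mathcal M\le S$. ∎

## 4. The influence of one point

Fix $f$ and $\theta$. By the Green representation and (2), uniformly in $L\ge1$,
$$|\nabla^j\phi^L(x)|\le C_{f,j}\langle x\rangle^{1-d-j}\quad\text{on }\mathbb T_L.\tag{12}$$
Moreover, $\phi^L\to\phi^\infty$ locally smoothly as $L\to\infty$.

On $\mathbb T$, put
$$g=Rf^L(\cdot/R),\qquad\phi=R^2\phi^L(\cdot/R),\qquad F=F^L(\cdot/R),\qquad P(y)=(1+|y|/R)^{-d-1}.$$
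For $y\in\mathbb T$ and $z\in\mathbb R^d$ define
$$H(y,z)=(g(y+\theta z)-g(y))\cdot z+\phi(y+z)-\phi(y)-\nabla\phi(y)\cdot z.$$
We have $|\nabla^{j+1}g|+|\nabla^{j+2}\phi|\le CR^{-j}P$ for $j\ge0$, and $P(y+z)\le\langle z\rangle^{d+1}P(y)$. Taylor's formula therefore gives
$$|H|+|\partial_zH|\le C\langle z\rangle^{d+3}P(y),\qquad|\partial_yH|+|\partial_zH-2F(y)z|\le CR^{-1}\langle z\rangle^{d+3}P(y).\tag{13}$$

Define
$$\mathcal G(\nu)=\int H(y,v_\nu(y))\,dy,\qquad\mathcal Q(\nu)=\int F\nabla U_\nu\cdot\nabla U_\nu,\qquad U_\nu=\tilde\Gamma*\nu.$$
The field $g+\nabla\phi$ is divergence-free, so it is orthogonal to the gradient $v_\nu$. Hence
$$\mathcal G(\nu)=\int g(y+\theta v_\nu)\cdot v_\nu\,dy+\int\phi\,d\nu.\tag{14}$$
Undoing the dilation, we find
$$Z_\theta(f)-\nabla u(f)=-R^{-d/2-2}\mathcal G(\mu),\qquad Q(f)=R^{-2}\mathcal Q(\mu).\tag{15}$$
The fields $v_\mu$ and $\nabla U_\mu$ are stationary. Also $\int F=0$, and $\int H(y,z)\,dy=0$ for each $z$. Therefore
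$$\mathbb E\mathcal G(\mu)=\mathbb E\mathcal Q(\mu)=0.\tag{16}$$

Fix $\varepsilon\in(0,1/4)$, take $\delta=\varepsilon/(2d+6)$ in the definition of $K_a$, and put
$$\Omega(a)=(1+|a|/R)^{1-d+\varepsilon}.$$

**Proposition 4.** Almost surely,
$$|(\mathcal G-\mathcal Q)(\mu')-(\mathcal G-\mathcal Q)(\mu)|\le CR^{2\varepsilon}\sum_{a\in\{X_1,X_1'\}}K_a^C\,\Omega(a).$$

*Proof.* Fix the configuration. Throughout, $a\in\{X_1,X_1'\}$.

**Step 1: smoothing.** For $s\in(0,1/2)$, let $\nu_t^s=s+(1-s)\eta_s*\mu_t$. This is a smooth positive density.

If $s\to0$ and $t_s\to t$, the normalized convex potentials of $\nu^s_{t_s}$ converge locally uniformly to that of $\mu_t$, by compactness and uniqueness. Their gradients then converge almost everywhere and boundedly. So $(\mathcal G-\mathcal Q)(\nu^s_t)\to(\mathcal G-\mathcal Q)(\mu_t)$.

Moreover, any limit of these gradients along converging points is a subgradient of the limit potential. By convexity, the bound $|x-y|\le K_a\langle y-a\rangle^\delta$ holds for every subgradient $x$ of that potential at $y$. By compactness, for all small $s$ we therefore have
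$$|v_{\nu^s_t}(y)|\le2K_a\langle y-a\rangle^\delta\qquad\text{for all }t,y.\tag{17}$$
Fix such an $s$. Write $\nu=\nu^s_t$, and let $\varphi,v,T,A,U$ be the associated objects.

**Step 2: differentiation.** The potential solves $\nu(T)\det A=1$. The linearization of this equation in $\varphi$ is $\operatorname{div}(A^{-1}\nabla\,\cdot\,)$, which is invertible between mean-zero Hölder spaces. By the implicit function theorem, $\varphi$ is differentiable in $t$.

Differentiating $\int\zeta(T)=\int\zeta\nu$ and using (4) gives $-\operatorname{div}(A^{-1}\nabla\dot\varphi)=(\dot\nu/\nu)\circ T$. Thus $\dot v=(1-s)(\nabla\psi_{X_1'}-\nabla\psi_{X_1})$, where
$$-\operatorname{div}(A^{-1}\nabla\psi_a)=k_a-1/n,\qquad k_a=\frac{\eta_s(\cdot-a)}{\nu}\circ T.$$
We have $\int k_a=1$ and $0\le k_a\le2/(t(1-t))$. Hence $\|k_a\|_{L^2}^2\le2/(t(1-t))$.

By (17), $k_a$ is supported in $\{|y-a|\le16K_a^2\}$. So Proposition 3 applies, centered at $a$, with $K=16K_a^2$. Let $S$ now denote any quantity $CK_a^C(t(1-t))^{-1/2}$. We obtain
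$$\int_{B_1(y)}|\nabla\psi_a-A\nabla\tilde\Gamma_a|\le S\langle y-a\rangle^{-d+\varepsilon/2},\qquad\langle v(y)\rangle^{d+3}\le CK_a^C\langle y-a\rangle^{\varepsilon/2}.\tag{18}$$

Evaluate $H$ and its partial derivatives at $(y,v(y))$. Then
$$\frac d{dt}(\mathcal G-\mathcal Q)(\nu)=(1-s)(\mathcal I_{X_1'}-\mathcal I_{X_1})+o(1),\qquad \mathcal I_a=\int\partial_zH\cdot\nabla\psi_a-2\int F\nabla U\cdot\nabla\tilde\Gamma_a.$$
The term $o(1)$ comes from replacing $\eta_s*\tilde\Gamma_a$ by $\tilde\Gamma_a$. It tends to zero as $s\to0$, uniformly in $t$.

Since $(t(1-t))^{-1/2}$ is integrable, it suffices to prove
$$|\mathcal I_a|\le SR^{2\varepsilon}\Omega(a).\tag{19}$$

**Step 3: a cancellation.** The chain rule gives
$$A\,\partial_zH=\nabla[H(y,v(y))]+\partial_zH-\partial_yH.$$
Integrating the total derivative by parts, we get
$$\begin{aligned}\mathcal I_a={}&\int\partial_zH\cdot(\nabla\psi_a-A\nabla\tilde\Gamma_a)-\int H\,\Delta\tilde\Gamma_a\\&+\int(\partial_zH-2Fv-\partial_yH)\cdot\nabla\tilde\Gamma_a+2\int F\nabla\tilde\Gamma_a\cdot(v-\nabla U).\end{aligned}\tag{20}$$
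Put
$$V(y)=P(y)\big(\langle y-a\rangle^{-d}+R^{-1}\langle y-a\rangle^{1-d}\big).$$
By (2), (13) and (18), the first three terms of (20) are at most $S\int\langle y-a\rangle^\varepsilon V$ in absolute value.

Splitting the domain at $|y-a|=(R+|a|)/2$ shows that
$$\int P(y)|y-a|^{-\alpha}dy\le C_\alpha R^d(R+|a|)^{-\alpha}\qquad(0<\alpha<d).\tag{21}$$
Using this with $\alpha=d-\varepsilon$ and $\alpha=d-1-\varepsilon$ gives
$$\int\langle y-a\rangle^\varepsilon V\le CR^\varepsilon\Omega(a).\tag{22}$$

**Step 4: the last term of (20).** Put $\sigma=F\nabla\tilde\Gamma_a$ and $\zeta=\Gamma*\operatorname{div}\sigma$. The field $\sigma+\nabla\zeta$ is divergence-free, and $v-\nabla U$ is a gradient. Also $-\Delta U=\eta*\nu-1$, and $T$ pushes Lebesgue measure forward to $\nu$. Therefore
$$\int\sigma\cdot(v-\nabla U)=\int\big[(\eta*\zeta)(y+v)-\zeta(y)-\nabla\zeta(y)\cdot v\big]dy.$$
Since $\eta$ is even, the integrand is bounded by $C\langle v\rangle^2\sup_{B_{\langle v\rangle}(y)}|\nabla^2\zeta|$.

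To bound $\nabla^2\zeta$, note that $R^{-1}|\sigma|+|\nabla\sigma|+|\nabla^3\sigma|\le CV$. Take a cutoff $\chi\in C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$, and write
$$\Gamma=\chi\Gamma+(\chi(\cdot/R)-\chi)\Gamma+(1-\chi(\cdot/R))\Gamma.$$
The expression $\nabla^2\zeta$ contains three derivatives. Put respectively zero, two and three of them on these kernels, and the rest on $\sigma$. Since $V$ varies by a bounded factor on unit balls, (2) gives
$$|\nabla^2\zeta|\le C\,\mathcal K*V,\qquad\mathcal K(z)=\langle z\rangle^{-d}(1+|z|/R)^{-1}.$$
Moreover $\mathcal K(z+z')\le\langle z'\rangle^{d+1}\mathcal K(z)$. By (18) and (22),
$$\begin{aligned}\Big|\int\sigma\cdot(v-\nabla U)\Big|&\le C\int\langle v\rangle^{d+3}\,\mathcal K*V\\&\le CK_a^C\int\langle z\rangle^\varepsilon\mathcal K(z)\,dz\int\langle y-a\rangle^\varepsilon V(y)\,dy\le CK_a^CR^{2\varepsilon}\Omega(a).\end{aligned}$$
This proves (19). ∎

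## 5. Proof of Theorem B

**Lemma 5.** Let $\mathcal F$ be a bounded measurable function of $\mu$ such that
$$|\mathcal F(\mu')-\mathcal F(\mu)|\le\Omega(X_1)Y+\Omega(X_1')Y'.$$
Suppose $Y,Y'\ge0$ and $\mathbb E[Y^q\mid X_1]+\mathbb E[Y'^q\mid X_1']\le C_q$ for all $q$. Then $\|\mathcal F-\mathbb E\mathcal F\|_q\le C_q'R^{d/2}$ for all $q<\infty$.

*Proof.* Let $\mathcal F^{(i)}$ be the value of $\mathcal F$ after resampling $X_i$. The moment Efron–Stein inequality [BBLM, Theorem 2], with Jensen's inequality, gives for $q\ge1$
$$\|\mathcal F-\mathbb E\mathcal F\|_{2q}^2\le C_q\Big\|\sum_i(\mathcal F-\mathcal F^{(i)})^2\Big\|_q.$$
Let $Y_i$ be the analogue of $Y$ for the index $i$. Put $p_i=\Omega(X_i)^2\le1$ and $\Sigma=\sum_ip_i$. Since $2(d-1-\varepsilon)>d$, we have $\mathbb E\Sigma=\int\Omega^2\le CR^d$. By (3), $\|\Sigma\|_q\le C_qR^d$ for every $q$.

By the Hölder and Cauchy–Schwarz inequalities,
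$$\mathbb E\Big(\sum_ip_iY_i^2\Big)^q\le\big(\mathbb E\Sigma^{2q-1}\big)^{1/2}\Big(\mathbb E\sum_ip_iY_i^{4q}\Big)^{1/2}\le CR^{dq}.$$
The primed terms are treated in the same way. ∎

Lemmas 1 and 5, Proposition 4 and (16) give
$$\|\mathcal G(\mu)-\mathcal Q(\mu)\|_q\le CR^{d/2+2\varepsilon}.\tag{23}$$
Since $\varepsilon$ is arbitrary, (15) turns this into the first assertion of Theorem B.

It remains to bound $\mathcal Q$. Write
$$\mathcal Q(\nu)=\iint\mathsf b\,d\nu\,d\nu,\qquad\mathsf b(a,a')=\int F\nabla\tilde\Gamma_a\cdot\nabla\tilde\Gamma_{a'}.$$
The kernel $\mathsf b$ is symmetric and has mean zero in each variable. Let $r=2d/(d+2)$. The Hardy–Littlewood–Sobolev and Hölder inequalities give
$$\|\mathsf b(a,\cdot)\|_{L^2}+\|\mathsf b(a,\cdot)\|_{L^\infty}\le C\|P\,\langle\cdot-a\rangle^{1-d}\|_{L^r}\le C\alpha_R\,\Omega(a),$$
where $\alpha_R=R^{1/2}$ for $d=3$ and $\alpha_R=R^\varepsilon$ for $d\ge4$.

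For $d=3$, the last step is (21) with $\alpha=12/5$. For $d\ge4$ we have $(d-1)r\ge d$, and the same splitting bounds the $r$-th power of the $L^r$ norm by
$$CP(a)^r\log(2R+|a|)+CR^d(R+|a|)^{-(d-1)r}.$$

Now
$$\mathcal Q(\mu')-\mathcal Q(\mu)=\int[\mathsf b(X_1',\cdot)-\mathsf b(X_1,\cdot)]\,d(\mu+\mu').$$
Apply Rosenthal's inequality to $X_2,\dots,X_n$, conditionally on $X_1,X_1'$, and use the $L^\infty$ bound for the two remaining atoms. This shows that $\mathcal Q/\alpha_R$ satisfies the hypothesis of Lemma 5. Hence $\|\mathcal Q(\mu)\|_q\le C\alpha_RR^{d/2}$. Together with (15) and (23), this proves the second assertion. ∎

## 6. Proof of Theorem A

We return to the original scale. We use [GH, Theorem 2.7]: for $\ell$ large, noninteger $\gamma>0$ and any distribution $Z$,
$$\|Z\|^p_{W^{-\gamma,p}(B_\ell)}\le C\int_0^1s^{p\gamma}\|\eta_s*Z\|^p_{L^p(B_{2\ell})}\frac{ds}s.\tag{24}$$

**Scales $s\ge1/R$.** By (1), (12), Rosenthal's inequality and Theorem B, $\|Z_\theta(f)\|_q\le C$ uniformly in $R,L\ge1$. By scaling and stationarity, the $i$-th component of $\eta_s*Z_\theta(x)$ has the law of $s^{1-d/2}Z_\theta(\eta\,\mathbf e_i)$ with parameters $(sR,L/s)$. Thus
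$$\|\eta_s*Z_\theta(x)\|_q\le Cs^{1-d/2}\qquad(1/R\le s\le1).\tag{25}$$

**Scales $s<1/R$.** By Lemma 1 and (25), both $Z_0(x)$ and $\eta_{1/R}*Z_1(x)$ have $L^q(\mathbb P)$ norm at most $CR^{d/2-1}$. By Minkowski's inequality, these two fields satisfy (25) for all $s\in(0,1]$.

For $Z_1$ itself, put $\gamma_0=d(1-1/p)\ge d/2$, and let $\square$ be a cube of side $1/R$. By Lemma 1, the total variation of $Z_1$ on the concentric tripled cube is at most $R^{-d/2-1}Y_\square$, where $Y_\square$ has bounded moments. Young's inequality gives
$$\|\eta_s*Z_1\|_{L^p(\square)}\le C|\square|^{1/p}R^{d/2-1}(sR)^{-\gamma_0}Y_\square.\tag{26}$$
Together with (25), this shows that $s^{\gamma_0}\|\eta_s*Z_1\|_{L^p(B_{2\ell})}$ has bounded moments, uniformly in $s\in(0,1]$.

**Conclusion.** By (24) and Minkowski's inequality, all the claimed moments are bounded for noninteger $\gamma$ in the stated ranges. The compact embedding $W^{-\gamma',p}(B_\ell)\subset W^{-\gamma,p}(B_\ell)$ for $\gamma'<\gamma$ covers integer $\gamma$ and gives tightness.

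The summands in (1) are independent, centered and uniformly $O(R^{-d/2})$. Their total variance is $\int_{\mathbb T_L}(\phi^L)^2$, which tends to $\int(\phi^\infty)^2$ as $L\to\infty$, by (12). Lindeberg's theorem and Theorem B identify the limit of $Z_\theta(f)$ for each $f$, and hence the limit law of $Z_\theta$. The argument for fixed $L$ is the same.

Finally, $Z_1(f-\eta_{1/R}*f)\to0$ in probability by the norm bound on $Z_1$. So $\eta_{1/R}*Z_1$ has the same limit. ∎

## 7. Proof of Theorem C, part 1

Let $d=3$. By Theorem B, it suffices to show that $Q(f)\to I_2(\mathsf b^\infty)$ in law.

Let $\Gamma^L$ be the Green function of $\mathbb T_L$, and put $\mathsf g=\eta_{1/R}*\nabla\Gamma^L$. Then
$$Q(f)=R^{-3}\sum_{i,j}\mathsf b^{R,L}(X_i,X_j),\qquad\mathsf b^{R,L}(a,a')=\int_{\mathbb T_L}F^L(y)\,\mathsf g(y-a)\cdot\mathsf g(y-a')\,dy.$$

**The diagonal.** The terms with $i=j$ are independent and centered, since $\int F^L=0$. In the notation of Section 5, their sum has variance
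$$R^{-4}\int\mathsf b(a,a)^2da\le CR^{-4}\|P*\langle\cdot\rangle^{-4}\|_{L^2}^2\le C/R.$$

**Convergence of the kernels.** We have $|\mathsf g(z)|\le C|z|^{-2}$, and $\mathsf g\to\nabla\Gamma^\infty$ away from $0$. Both on $\mathbb T_L$ and on $\mathbb R^3$, the Hardy–Littlewood–Sobolev inequality gives
$$\Big\|\int\frac{|h(y)|\,dy}{|y-a|^2|y-a'|^2}\Big\|^2_{L^2(da\,da')}\le C\iint\frac{|h(y)||h(y')|}{|y-y'|^2}\le C\|h\|^2_{L^{3/2}}.\tag{27}$$
By (12) and (27), restricting the $y$-integral to a large fixed ball $B_M$ changes the kernels by a uniformly small amount in $L^2$.

For $y\in B_M$, $a\in\square_L$ and $L\ge6M$, the torus distance from $y$ to $a$ is at least half the Euclidean distance. So dominated convergence applies to the restricted kernels. Hence $\mathbf 1_{\square_L\times\square_L}\mathsf b^{R,L}\to\mathsf b^\infty$ in $L^2(\mathbb R^6)$.

**The limit.** Put $\mathcal U(h)=R^{-3}\sum_{i\ne j}h(X_i,X_j)$. If $h$ is symmetric with mean zero in each variable, then $\mathbb E\,\mathcal U(h)^2\le2\|h\|_{L^2}^2$. Also $\mathbb EI_2(h)^2=2\|h\|_{L^2}^2$.

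Mean-zero test functions are dense in $L^2(\mathbb R^3)$. So it suffices to treat finite sums $h=\sum_k\lambda_kh_k\otimes h_k$ with $h_k\in C_c^\infty$ and $\int h_k=0$. For these, the central limit theorem and the law of large numbers give, in law,
$$\mathcal U(h)=\sum_k\lambda_k\Big[\Big(R^{-3/2}\sum_ih_k(X_i)\Big)^2-R^{-3}\sum_ih_k(X_i)^2\Big]\to\sum_k\lambda_k\big[\mathcal W(h_k)^2-\|h_k\|_{L^2}^2\big]=I_2(h).$$

**Nondegeneracy.** Suppose $\theta=1$ and $\mathsf b^\infty=0$. Testing with $\Delta h\otimes\Delta h$ gives $\int F^\infty\nabla h\cdot\nabla h=0$ for all $h\in C_c^\infty$. Taking rapidly oscillating $h$ gives $F^\infty=0$.

Since $\operatorname{tr}F^\infty=\frac12\operatorname{div}f$, it follows that $\phi^\infty=0$. Then $Df+Df^T=0$, so $f=0$. Finally, a nonzero element of the second Wiener chaos has positive fourth cumulant, so it is not Gaussian. ∎

## 8. Proof of Theorem C, part 2

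We use the notation of Section 4, with $\theta=1$ and $v=v_\mu$. Take $L$ so large that $f$ is supported inside $\square_L$. Since $f$ is a gradient, $g=-\nabla\phi$.

Put $\Xi=\int\operatorname{div}g\,d\mu$. Then $\mathbb E\Xi^2=\int(\operatorname{div}g)^2\le CR^d$. By (15) and the Cauchy–Schwarz inequality, it suffices to prove
$$\mathbb E[\mathcal G(\mu)\Xi]\ge cR^d.\tag{28}$$

**Step 1: a second variation.** Let $\Phi_\tau$ be the flow of $g$, and let $\mathcal C_\tau$ be half the optimal cost for $(\Phi_\tau)_\#\mu$. Keeping the original cells gives the competitor
$$\mathcal C^0_\tau=\tfrac12\int|\Phi_\tau(T(y))-y|^2dy\ge\mathcal C_\tau,$$
with equality at $\tau=0$.

Put $\mathcal S(\mu)=\int g(T)\cdot v$. The function $\tau\mapsto\mathcal C_\tau$ is Lipschitz. Making the same comparison at each time shows that its derivative is $\mathcal S((\Phi_\tau)_\#\mu)$ almost everywhere. By a change of variables,
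$$\frac d{d\tau}\mathbb E\mathcal C_\tau=\mathbb E\Big[\mathcal S\prod_i\det D\Phi_{-\tau}(X_i)\Big]=\mathbb E\mathcal S-\tau\,\mathbb E[\mathcal S\Xi]+O_N(\tau^2).$$
On the other hand,
$$\mathbb E\mathcal C_\tau^0=\mathbb E\mathcal C_0+\tau\mathbb E\mathcal S+\frac{\tau^2}2\mathbb E\int\big(|g(T)|^2+(Dg\,g)(T)\cdot v\big)+O_N(\tau^3).$$
We have $\mathbb E\int|g(T)|^2=\int|g|^2$. By stationarity and $\int v=0$,
$$\mathbb E\int(Dg\,g)(T)\cdot v=\Big(\int Dg\,g\Big)\cdot\mathbb Ev(0)=0.$$
Also $\mathbb E[\Xi\int\phi\,d\mu]=\int\phi\operatorname{div}g=\int|g|^2$. Using (14), we conclude that
$$\mathbb E[\mathcal G(\mu)\Xi]=\lim_{\tau\to0}\frac2{\tau^2}\mathbb E[\mathcal C_\tau^0-\mathcal C_\tau].\tag{29}$$

**Step 2: tilting facets.** In $\mathbb R^d$, the cells of $T$ are convex polytopes of volume one. Consider a facet between the cells of two sites $x$ and $x'=x+\ell\mathbf n$, where $|\mathbf n|=1$. This facet is orthogonal to $\mathbf n$. Suppose its relative interior contains a closed disc $y_0+\mathsf D$, where $\mathsf D=\{z\perp\mathbf n:|z|\le r\}$.

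Put $b=g(x')-g(x)$. Move the interface over the disc to the graph $y_0+z-\tau\ell^{-1}(b\cdot z)\mathbf n$. For small $\tau$ only these two cells change, and their volumes are preserved by symmetry.

Since $\Phi_\tau(x')-\Phi_\tau(x)=\ell\mathbf n+\tau b+O(\tau^2)$, the cost $\mathcal C^0_\tau$ changes by
$$\int_{\mathsf D}\int_0^{-\tau b\cdot z/\ell}(z+t\mathbf n)\cdot(\ell\mathbf n+\tau b)\,dt\,dz+O(\tau^3)=-\frac{\tau^2}{2\ell}\int_{\mathsf D}(b\cdot z)^2dz+O(\tau^3).$$
For small $\tau$, this can be done periodically and simultaneously on distinct facets. Let $b^\perp$ be the component of $b$ orthogonal to $\mathbf n$. Summing over any chosen facets on $\mathbb T$, we get
$$\liminf_{\tau\to0}\frac2{\tau^2}(\mathcal C^0_\tau-\mathcal C_\tau)\ge c_d\sum\frac{r^{d+1}|b^\perp|^2}{\ell}.\tag{30}$$

**Step 3: many facets contribute.** Since $f\neq0$ has compact support, there is a point $x_0$ where the symmetric matrix $M_0=Df(x_0)$ is not a multiple of the identity. Let $z\in\mathbb Z^d\cap B_{c_0R}(Rx_0)$, with $c_0$ to be chosen.

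By Lemma 1, $K_z\le C_1$ with probability at least $3/4$. On this event the cell containing $z$, its site, and the sites of all adjacent cells lie in a ball $B_{C_2}(z)$.

For $C_3$ large and $c_1$ small, the following also holds with probability at least $3/4$: this ball contains at most $C_3$ sites, and every pair of them satisfies $\ell\ge c_1$ and $|(M_0\mathbf n)^\perp|\ge c_1$. Indeed, the eigendirections of $M_0$ form a null set, so the expected number of offending pairs tends to zero with $c_1$, uniformly in large $N$.

On both events, the cell containing $z$ has volume one, bounded diameter and at most $C_3$ facets. Hence one facet has area bounded below. Being convex and of bounded diameter, this facet contains in its relative interior a disc of radius $r\ge c_2$.

If $c_0$ is small and $R$ is large, then $|b-\ell M_0\mathbf n|\le c_1\ell/2$. So $|b^\perp|\ge c_1\ell/2$, and this facet contributes at least a fixed $c>0$ to (30).

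There are at least $cR^d$ points $z$. Each selects such a facet with probability at least $1/2$, and each facet is selected by boundedly many $z$. Since $\mathcal C_\tau^0\ge\mathcal C_\tau$, Fatou's lemma applies in (29), and (28) follows. ∎
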